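\documentclass[reqno,11pt]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\dv}{div}

\title[Strong collapse of attractive BEC]{Strong collapse of attractive Bose-Einstein condensates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions to the three dimensional focusing cubic Schr\"odinger equation which undergo the strong quasi-classical collapse predicted by Zakharov and Kuznetsov in 1986. The density converges to an inverted parabola at the scale $(T-t)^{2/5}$, the gradient blows up like $(T-t)^{-3/5}$, and all but an arbitrarily small fraction of the mass falls into one point. The proof rests on a vacuum-free collapsing solution of the Euler equations with negative pressure, and on a linearized virial identity whose weight follows the fluid.
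\end{abstract}

\maketitle

\section{Introduction}

A Bose-Einstein condensate whose atoms attract each other cannot hold arbitrarily many particles. Above a critical size the cloud contracts, and its density becomes very large in a short time. In the absence of a trap, the mean-field model for this collapse is the Gross-Pitaevskii equation
\begin{equation}\label{GP}
i\partial_tu+\tfrac12\Delta u=\lambda_1|u|^2u+\lambda_2(K\ast|u|^2)u,\qquad K(x)=\frac{x_1^2+x_2^2-2x_3^2}{|x|^5},
\end{equation}
where $\lambda_1$ and $\lambda_2$ measure the contact and the dipolar interaction. This paper deals with an attractive contact interaction, $\lambda_1=-1$ and $\lambda_2=0$, that is, with
\begin{equation}\label{NLS}
i\partial_tu+\tfrac12\Delta u+|u|^2u=0,\qquad x\in\R^3.
\end{equation}
The mass $\|u\|_{L^2}^2$ and the energy $\frac12(\|\nabla u\|_{L^2}^2-\|u\|_{L^4}^4)$ are conserved.

\emph{Whether} collapse occurs is decided by virial arguments. For \eqref{NLS} they go back to Glassey \cite{Gla}, Ogawa and Tsutsumi \cite{OT} and Martel \cite{Mar}. Bellazzini and Forcella \cite{BF}, whose work is our starting point, proved that non-scattering solutions to \eqref{GP} and \eqref{NLS} below the ground state energy blow up, provided they are cylindrically symmetric with $x_3u\in L^2$. For \eqref{NLS} these two assumptions were recently removed by Yang \cite{Yang}, see also \cite{LY}. All such arguments proceed by contradiction, and they do not say \emph{how} the condensate collapses.

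Three mechanisms have been described rigorously for \eqref{NLS}, see the survey in \cite{DS}. The self-similar solutions of Donninger and Sch\"orkhuber \cite{DS} and of Dahne and Figueras \cite{DF} satisfy $\|\nabla u\|_{L^2}\sim(T-t)^{-1/4}$. Their collapse is \emph{weak}, since no mass reaches the singularity. Holmer and Roudenko \cite{HR} and Zwiers \cite{Zw} concentrate a two dimensional soliton on a circle. Merle, Rapha\"el and Szeftel \cite{MRS} and Holmer, Perelman and Roudenko \cite{HPR} carry mass to a point on a thin contracting shell made of a one dimensional soliton, with rate $(T-t)^{-2/3}$.

A fourth scenario, in which the cloud falls into its center as a whole, was proposed by Zakharov and Kuznetsov \cite{ZK}. With $u=\sqrt\rho\,e^{i\phi}$, equation \eqref{NLS} becomes
\begin{equation}\label{Mad}
\partial_t\rho+\dv(\rho\nabla\phi)=0,\qquad \partial_t\phi+\tfrac12|\nabla\phi|^2-\rho-\frac{\Delta\sqrt\rho}{2\sqrt\rho}=0.
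\end{equation}
Dropping the last term gives the Euler system with negative pressure,
\begin{equation}\label{Euler}
\partial_t\rho+\dv(\rho\nabla\phi)=0,\qquad \partial_t\phi+\tfrac12|\nabla\phi|^2=\rho .
\end{equation}
For $t<0$ it is solved, on the support of $\rho$, by
\begin{equation}\label{ZKsol}
\rho=|t|^{-6/5}R_0\Big(\frac{x}{|t|^{2/5}}\Big),\qquad \nabla\phi=\frac{2x}{5t},\qquad R_0(y)=\frac3{25}(1-|y|^2)_+ .
\end{equation}
This is the \emph{strong quasi-classical collapse}. To our knowledge it has remained formal, and there are two obstructions to justifying it. The neglected term is infinite at the edge of the cloud. Moreover \eqref{Euler} is elliptic in space-time, and the corresponding modulational instability of \eqref{NLS} amplifies errors by $\exp(c|t|^{-1/5})$ in either time direction.

Our main result is that this collapse does occur. We write $\Sigma^n=\{u\in H^n(\R^3):|x|^nu\in L^2\}$ and $M_0=\int R_0\,dy=8\pi/125$.

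\begin{theorem}\label{thm:main}
Let $n\ge2$ be an integer and $\epsilon>0$. There exist $T>0$, a radial solution $u\in\mathcal C([-T,0);\Sigma^n)$ to \eqref{NLS}, and $u^*\in L^2$ with $\|u^*\|_{L^2}\le\epsilon$, such that as $t\uparrow0$
\begin{gather}
\sup_{y\in\R^3}\Big||t|^{6/5}\big|u(t,|t|^{2/5}y)\big|^2-R_0(y)\Big|\to0,\label{m1}\\
|u(t)|^2\rightharpoonup M_0\,\delta_0+|u^*|^2\quad\text{as measures},\label{m2}\\
|t|^{6/5}\|\nabla u(t)\|_{L^2}^2\to\tfrac{12}{175}M_0.\label{m3}
\end{gather}
Moreover $u(t)\to u^*$ in $L^2(|x|>r)$ for every $r>0$.
\end{theorem}

\begin{remark}
By the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, the collapsing mass can be any positive number. The rate and the profile do not depend on $n$, so they are not an effect of low regularity.
\end{remark}

\begin{remark}
We claim no stability, and the strong collapse is expected to be unstable \cite{ZK}. We also do not treat $\lambda_2\neq0$. Radial symmetry is essential in our proof, and convolution with $K$ destroys it.
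\end{remark}

The proof has the following ingredients.
\begin{itemize}
\item We remove the vacuum. We build a smooth solution to \eqref{Euler} with $\rho>0$ in which the cloud \eqref{ZKsol} slowly evaporates through its edge. The flux is integrable, so a positive mass still collapses. The flux also decays more slowly than any power of $|t|$, so the last term in \eqref{Mad} is negligible everywhere, the edge included.
\item We solve the linearization of \eqref{Euler} with any power weight. This gives a solution to \eqref{NLS} up to an error vanishing to infinite order at the singular point.
\item We never solve a Cauchy problem in time. A virial identity gives an a priori estimate for the linearization of \eqref{NLS}, for functions with compact support in time. In this identity the attraction has a favorable sign. Duality then yields a right inverse with only a polynomial loss, and a contraction argument concludes.
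\end{itemize}
Driving a Schr\"odinger singularity by an Euler flow was made rigorous by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for defocusing equations, where the Euler system is hyperbolic. We also use three classical ideas: Morawetz multipliers \cite{Mor}, exponential weights that avoid the indicial roots \cite{AN}, and the abstract Cauchy-Kovalevskaya theorem \cite{Ni}.

\subsection{Notation and structure of the paper}
We set $r=|x|$ and $\tau=-t$. For $(t,x)\ne0$ we define $\ell>0$ by $t^2\ell^{-5}+r^2\ell^{-2}=1$. Then $\ell$ is smooth, $r\le\ell\sim|t|^{2/5}+r$, and $\ell(\lambda^{5/2}t,\lambda x)=\lambda\ell(t,x)$. Let
\[
\Omega(\theta,\lambda)=\{t<\theta r^{5/2},\ \ell<\lambda\}.
\]
An exponent $\gamma\pm$ stands for $\gamma\pm\varepsilon$, where $\varepsilon>0$ is arbitrary and constants may depend on it. We write $f\in\cS^\gamma$ if
\[
|\partial_t^i\partial_x^\alpha f|\lesssim_{i,\alpha}\ell^{\gamma-5i/2-|\alpha|-}\qquad\text{for all }i,\alpha
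\]
on some $\Omega(\theta,\lambda)$ with $\theta,\lambda>0$, or on its part $t<0$ if $f$ is only defined there. We fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Unlabelled norms are $L^2$ norms.

Section \ref{sec:2} constructs the Euler flow and the virial weight. Section \ref{sec:3} treats the linearized Euler system and builds the approximate solution. Section \ref{sec:4} contains the virial estimate, and Section \ref{sec:5} the proof of Theorem \ref{thm:main}. A Cauchy-Kovalevskaya lemma is proved in Appendix \ref{app}.

\section{A collapsing Euler flow without vacuum}\label{sec:2}

\subsection{Construction of the flow}
Let $v=\partial_r\phi$ and $D=\partial_t+v\partial_r$. For $t<0$ we use the variables
\[
s=-\log\tau,\qquad y=r\tau^{-2/5},\qquad \rho=\tau^{-6/5}R,\qquad v=\tau^{-3/5}\big(b-\tfrac25y\big).
\]
Then $\tau D=\partial_s+b\partial_y$. With $\delta=\frac15$ and $\kappa=\frac6{25}$, system \eqref{Euler} reads
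\begin{equation}\label{Eu2}
R_s+y^{-2}(y^2Rb)_y=0,\qquad b_s+bb_y+\delta b=R_y+\kappa y .
\end{equation}
We put
\[
Z=R+b^2,\qquad \mu(s)=e^{-\sqrt s},\qquad j(s)=-\mu'(s).
\]
Outside the cloud we use $\sigma=-\frac52\log r$ and $\vartheta=tr^{-5/2}$, so that $y=1$ corresponds to $\vartheta=-1$.

Particles which leave the edge $r=\tau^{2/5}$ at time $-\tau_0$ and then move freely follow the tangent lines
\[
r=\tfrac35\tau_0^{2/5}-\tfrac25\tau_0^{-3/5}t,\qquad t>-\tau_0 .
\]
Since $\partial r/\partial\tau_0=\kappa\tau_0^{-8/5}(\tau_0+t)>0$, these lines foliate $\{r>0,\vartheta>-1\}$. They define an analytic velocity $v_\infty=r^{-3/2}V_\infty(\vartheta)$, and
\begin{equation}\label{ball}
r-tv_\infty=\tfrac35\tau_0^{2/5},\qquad r\big(1-\tfrac52\vartheta V_\infty\big)=\tfrac35\tau_0^{-3/5}(\tau_0+t)>0 .
\end{equation}

\begin{prop}\label{prop:euler}
There are $\lambda_*>0$, $y_0\in(0,\frac14)$ and a smooth radial solution to \eqref{Euler} on $\Omega(1,\lambda_*)$, with $\rho>0$, $\rho^{\pm1}\in\cS^{\mp3}$ and $\nabla\phi\in\cS^{-3/2}$, which has the following properties.
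\begin{enumerate}
\item[(i)] As $s\to\infty$, $R\to R_0$ uniformly for $y\le1+y_0$. Also $(R,b)\to(R_0,0)$ with all derivatives, locally uniformly for $y<1$.
\item[(ii)] For $|y-1|\le y_0$, with $j=j(s)$,
\[
Rb\sim j,\qquad Z\sim|1-y|+j^{2/3},\qquad |b_s|\lesssim j^{1/3},\qquad -\frac{ZR_y}R,\ \frac{Zb_y}b\in\Big[\frac\kappa2,\frac{3\kappa}2\Big].
\]
Moreover $R\sim Z$ if $y\le1$, and $b^2\sim Z$ if $y\ge1$.
\item[(iii)] As $\sigma\to\infty$, $(r^3\rho/j(\sigma),r^{3/2}v)\to(P_\infty,V_\infty)(\vartheta)$ with all derivatives in $(\sigma,\vartheta)$, locally uniformly for $\vartheta\in(-1,1]$. Here $P_\infty>0$.
\end{enumerate}
\end{prop}

\begin{proof}
We prescribe $R(s,0)=\frac\kappa2+\mu(s)$ and integrate outwards from the axis. In terms of $f=Rb$ and $X=R-\frac12b^2$, the problem is
\begin{equation}\label{int}
f=-\int_0^y\Big(\frac{y'}y\Big)^2R_s\,dy',\qquad X=\frac\kappa2(1-y^2)+\mu(s)+\int_0^y(\partial_s+\delta)b\,dy'.
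\end{equation}
If $f>0$, the equation $\frac12b^3+Xb=f$ has a unique positive root, which determines $b$ and $R>0$. This solution is also analytic near $\{f=0,X>0\}$. We have
\begin{equation}\label{diff}
dR=\frac{b\,df+R\,dX}Z,\qquad db=\frac{df-b\,dX}Z,\qquad Z\sim|X|+f^{2/3},\qquad b\lesssim f^{1/3}+X_-^{1/2}.
\end{equation}
Consider a base point with $\bar R,\bar b\ge0$ and $\bar Z>0$. By homogeneity and compactness of the arc $\{\bar Z=1\}$, the functions $R,b$ extend holomorphically to
\begin{equation}\label{poly}
|f-\bar f|\le c\bar Z^{3/2},\qquad|X-\bar X|\le c\bar Z,
\end{equation}
with $c>0$ absolute. There $|R-\bar R|\le\bar Z/10$ and $|b-\bar b|\le\bar Z^{1/2}/10$, so that $|Z|\sim\bar Z$.

\smallskip\noindent\emph{The reference profile.}
Fix a large real $s_1$ and let $j=j(s_1)$. All limits below are for $s_1\to\infty$. Define
\[
\bar f=\frac{j\min(y,1)^3}{3y^2},\qquad \bar X'=\delta\,b(\bar f,\bar X)-\kappa y,\qquad\bar X(0)=\frac\kappa2+\mu(s_1).
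\]
Since $\bar b\ge0$, we have $\bar X\ge\frac\kappa2(1-y^2)$. On $[0,1]$ this gives $\bar b\lesssim\min(j^{1/3},j/(1-y))$, hence
\[
0\le\bar X-R_0\lesssim\mu(s_1)+j|\log j|=o(j^{2/3}).
\]
On $[1,2]$ it gives $\bar b\lesssim j^{1/3}+(y-1)^{1/2}$. Hence $\bar X'\le-\kappa/2$ on $[1,1+y_1]$, for some absolute $y_1>0$. Therefore $\bar Z\sim|1-y|+j^{2/3}$ on $[0,1+y_1]$.

Any uniform limit of $\bar X$ on $[1,1+y_1]$ solves $X'=\delta\sqrt{2X_-}-\kappa y$ with $X(1)=0$. The right-hand side is nonincreasing in $X$, so the solution is unique. It equals $-b_\infty^2/2$, where $b_\infty>0$ corresponds to $v_\infty$, because $v_\infty$ solves the pressureless equation.

\smallskip\noindent\emph{The solution for $y\le1+y_1$.}
Let $\Theta(y)=((1-y)_++j^{2/3})^{-1/2}$. This function is nondecreasing, and $\bar Z^{-1/2}\lesssim\Theta\le j^{-1/3}$. For complex $s$ with $|s-s_1|<\Lambda$ we look for
\[
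f=\bar f+c_1j\,\xi_1,\qquad X=\bar X+\mu(s)-\mu(s_1)+c_1j\Theta\,\xi_2,\qquad|\xi|<1 .
\]
For fixed $\Lambda$ we have $\mu'(s)/j\to-1$ on this disc. So \eqref{poly} holds if $c_1$ is a small absolute constant and $s_1$ is large. Denote the resulting functions by $R[\xi]$ and $b[\xi]$.

We claim that $|R[\xi]|\lesssim\Theta^{-2}$. For $y\le1$ this follows from $\Theta^{-2}\sim\bar Z$. If $y>1$ and $\bar b^2\ge\bar R$, then $|R|=|f/b|\lesssim j\bar Z^{-1/2}\lesssim j^{2/3}$. If $y>1$ and $\bar b^2\le\bar R$, then $\bar Z\lesssim\bar X\le j^{2/3}$. This proves the claim. Thus $|R|\Theta\lesssim\bar Z^{1/2}$, and \eqref{diff} gives
\begin{equation}\label{lip}
j^{-1}|\partial_\xi R|+(j\Theta)^{-1}|\partial_\xi b|\lesssim\bar Z^{-1/2}\lesssim|1-y|^{-1/2}.
\end{equation}
The last function is integrable, and the constants do not depend on $\Lambda$ or $s_1$. System \eqref{int} becomes
\[
\xi_1=g_1-\int_0^y\Big(\frac{y'}y\Big)^2\partial_s\frac{R[\xi]-R[0]}{c_1j}\,dy',\qquad
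\xi_2=g_2+\int_0^y\frac{\Theta(y')}{\Theta(y)}(\partial_s+\delta)\frac{b[\xi]-b[0]}{c_1j\Theta(y')}\,dy',
\]
where
\[
c_1jg_1=-\bar f-\mu'(s)\int_0^y\Big(\frac{y'}y\Big)^2\frac{R[0]}{Z[0]}\,dy',\qquad c_1j\Theta g_2=\int_0^y(\partial_s+\delta)(b[0]-\bar b)\,dy'.
\]
The ratio $R[0]/Z[0]$ is bounded and tends to $\mathbf 1_{\{y<1\}}$ for $y\neq1$. Hence $g_1\to0$ uniformly. By \eqref{diff}, $|g_2|\lesssim_\Lambda\int\sup_s|b[0]|(\bar Z\Theta)^{-1}dy'$. This integrand is $O(|1-y'|^{-1/2})$. It tends to zero for $y'\ne1$, since $b[0]\to0$ for $y'<1$ and $\Theta\to\infty$ for $y'>1$. Hence $g_2\to0$ uniformly too.

Lemma \ref{lem:CK} now gives a solution with $\xi\to0$ uniformly on any fixed disc centered at $s_1$. It is real for real $s$. By the uniqueness in that lemma, the solutions obtained from different $s_1$ agree. The iterates $f$ and $X$ are holomorphic in $|y|<\frac12$, odd and even respectively, and the same estimates hold along every complex ray. So the flow is smooth at the axis.

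\smallskip\noindent\emph{Proof of \textup{(i)} and \textup{(ii)}.}
By \eqref{diff} and \eqref{lip}, $|R-\bar R|\lesssim j\bar Z^{-1/2}$ and $|b-\bar b|\lesssim j^{1/3}$ for $|s-s_1|<2$. At $s=s_1$, Cauchy's inequality gives the same bounds for $R_s$ and $b_s$. There we also have $f=\bar f+o(j)$ and $X=\bar X+o(j^{2/3})$. This proves $R\gtrsim j$, the uniform convergence in (i), and all of (ii) except the bounds on $R_y$ and $b_y$.

Near $y=1$, equation \eqref{int} gives $X_y=-\kappa+O(Z^{1/2})$ and $f_y=O(jZ^{-1/2})=O(RbZ^{-1/2})$. By \eqref{diff},
\[
R_y=\frac RZ\big(-\kappa+O(Z^{1/2})\big),\qquad b_y=\frac bZ\big(\kappa+O(Z^{1/2})\big).
\]
This completes (ii) for small $y_0\le y_1$. For $y\ge\frac14$, the equations express $(R_y,b_y)$ rationally in $y,R,b,R_s,b_s$, with denominators $y$ and $Z$ only. Together with Cauchy's inequality in $s$, this bounds every derivative of $(R,b)$ by a power of $j^{-1}$. It also gives the convergence of derivatives in (i). For $1<y\le1+y_1$ it gives $(R/j,b)\to((3y^2b_\infty)^{-1},b_\infty)$, locally uniformly with all derivatives.

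\smallskip\noindent\emph{The solution for $y\ge1+y_1$.}
Write $\rho=jr^{-3}P$, $v=r^{-3/2}V$ and $G=\frac12V^2-jP$, still with the constant $j=j(s_1)$. The equations are
\[
\partial_\vartheta\big(P-\tfrac52\vartheta PV\big)=\tfrac52\partial_\sigma(PV),\qquad\partial_\vartheta\big(V-\tfrac52\vartheta G\big)=\tfrac52\partial_\sigma G+\tfrac12G .
\]
For $j=0$ they have the stationary solution given by $V_\infty$ and $P_\infty=c_2(1-\frac52\vartheta V_\infty)^{-1}$. For a suitable $c_2>0$, the data at $y=1+y_1$ converge to it on every fixed complex disc. By \eqref{ball}, the two quantities differentiated in $\vartheta$ are holomorphic coordinates near $(P_\infty,V_\infty)$. Lemma \ref{lem:CK}, applied to their deviations from the stationary values, extends the solution up to $\vartheta=1$ and yields (iii).

Finally, $\phi$ is a primitive of the closed form $v\,dr+(\rho-\frac12v^2)\,dt$. The symbol bounds hold because every power of $j^{-1}$ is $O(\ell^{0-})$.
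\end{proof}

\subsection{The virial weight}
We call $\{y\le1-y_0\}$ the \emph{core}, $\{|y-1|\le y_0\}$ the \emph{edge}, and the rest of $\Omega(1,\lambda_*)$ the \emph{exterior}. In the exterior the flow is highly supersonic, and our weights must be almost constant along trajectories. We therefore replace $\ell$ by $\varpi$, where
\[
\varpi^2=(r-tv)^2+t^2\rho,\qquad p=t^2\rho/\varpi^2\in[0,1].
\]
For $t<0$ we have $\varpi^2=\tau^{4/5}\Pi$ and $p=R/\Pi$, with $\Pi=(\frac35y+b)^2+R$.

\begin{lemma}\label{lem:varpi}
For small $\ell$ we have $\varpi\sim\ell$, and the following bounds hold.
\begin{itemize}
\item In the core, $\Pi_y\sim y$, $-p_y\sim y$, $R_y\le0$, $\tau|D\log\varpi|\lesssim1$ and $\tau Dp=o(1)$.
\item In the edge, $1\lesssim\Pi_y\lesssim1+b/Z$, $-p_y\gtrsim R/Z$, $\tau|D\log\varpi|\lesssim R/Z$ and $\tau|Dp|\lesssim j^{1/3}\sqrt R/Z$.
\item In the exterior, $\varpi_r\sim1$ and $r^{5/2}(|D\log\varpi|+|Dp|)+r|p_r|\lesssim j(\sigma)$.
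\end{itemize}
\end{lemma}

\begin{proof}
In the core, the even functions $R$, $\Pi$, $p$ converge in $C^2$ to $R_0$, $\frac3{25}(1+2y^2)$, $\frac{1-y^2}{1+2y^2}$. Elsewhere we use the consequence of \eqref{Euler}
\[
D\varpi^2=-2t(r-tv)\rho_r+2t\rho-t^2\rho\Delta\phi .
\]
With (iii) and \eqref{ball}, this gives the exterior bounds. With (ii), it gives the bound on $D\log\varpi$ in the edge. There we also have $\Pi_y=2(\frac35y+b)(\frac35+b_y)+R_y\ge\frac{18}{25}y-\frac9{25}$, which implies the bounds on $\Pi_y$ and $p_y$. Lastly, $\tau Dy=b$, $\tau DR=O(Rb/Z)$ and $\tau Db=O(j^{1/3}+b^2/Z)$. Hence $\tau|Dp|\lesssim R(b+j^{1/3})/Z$, and we conclude since $\sqrt R\,b\lesssim j^{1/2}$.
\end{proof}

For $t<0$ and $N$ large we define
\begin{equation}\label{def:a}
m=\int_0^r\rho\,r'^2\,dr',\qquad g=\varpi^{2N}e^{-N^4p},\qquad a=\frac{m\,g}{r^2\rho}.
\end{equation}

\begin{prop}\label{prop:a}
There is a constant $C$ such that, for every large $N$ and for $\ell$ small depending on $N$,
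\begin{equation}\label{prop-a}
a_r>0,\qquad a\le\frac CN\,\ell a_r,\qquad-a\rho_r\le\rho a_r,\qquad|a_t+va_r-av_r|\le\frac CN\sqrt\rho\,a_r .
\end{equation}
Moreover $a/r\le Ca_r$, $a/r\in\cS^{2N}$ and $a_r^{\pm1}\in\cS^{\pm2N}$.
\end{prop}

\begin{proof}
Since $Dm=0$ and $D(r^2\rho)=-v_rr^2\rho$, we have
\[
a_t+va_r-av_r=aD\log g,\qquad \frac{a_r}a=-\frac{\rho_r}\rho+J,\qquad J=\frac{r^2\rho}m-\frac2r+\frac{g_r}g .
\]
We use Lemma \ref{lem:varpi} in each region. In the core,
\[
\tau^{2/5}J\gtrsim y^{-1}+N^4y\gtrsim N^2,\qquad \rho_r\le0,\qquad\tau|D\log g|\lesssim N,\qquad R\sim1 .
\]
In the edge, $\tau^{2/5}J\gtrsim N+N^4R/Z$ and $-R_y/R\sim1/Z$. For $\ell$ small,
\[
\tau|D\log g|\lesssim\frac{NR+N^4j^{1/3}\sqrt R}Z\lesssim\frac{\sqrt R}N\,\frac{1+N^4R}Z .
\]
In the exterior, $rJ\gtrsim N$ and $r|\rho_r|\lesssim\rho$, while $r^{5/2}|D\log g|\lesssim N^4j$ and $r^{3/2}\sqrt\rho\sim\sqrt j$. These bounds give \eqref{prop-a} and $a/r\lesssim a_r$.

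Since $j$ is integrable, $m\sim r^3\ell^{-3}$. The symbol bounds follow from (i) in the core, and from $m_r=r^2\rho$ and $m_t=-r^2\rho v$ elsewhere.
\end{proof}

\section{The linearized Euler system and consequences}\label{sec:3}

Let $D^\dagger f=\partial_tf+\dv(f\nabla\phi)$. Eliminating the density from the linearization of \eqref{Euler} leads to the symmetric elliptic operator
\[
\cP\psi=D^\dagger D\psi+\dv(\rho\nabla\psi).
\]

\subsection{Weighted estimates for $\cP$}

\begin{lemma}\label{lem:P}
Let $0<\theta\le1$. For every $\gamma\in\R$ outside a discrete set and for $\lambda$ small,
\[
\|\ell^\gamma\psi\|\lesssim\|\ell^{\gamma+5}\cP\psi\|\qquad\text{for all real radial }\psi\in C_c^\infty(\Omega(\theta,\lambda)).
\]
\end{lemma}

\begin{proof}
Set
\[
Q=\iint\varpi^{2\gamma+5}\big(|D\psi|^2+\rho|\nabla\psi|^2\big),\qquad\cN^2=Q+\|\varpi^\gamma\psi\|^2,\qquad F=\|\ell^{\gamma+5}\cP\psi\| .
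\]
For small $\eta$, split $\|\varpi^\gamma\psi\|^2=\mathcal I+\mathcal{II}_\eta+\mathcal{III}_\eta$ according to the regions $y<1$, $1<y<1+\eta$, and the rest. In this proof $o(1)$ refers to $\lambda\to0$.

By Lemma \ref{lem:varpi}, the function $\varpi^5(|D\log\varpi|^2+\rho|\nabla\log\varpi|^2)$ is bounded, and it is $o(1)$ in the third region. Pairing $\cP\psi$ with $\varpi^{2\gamma+5}\psi$ therefore gives
\begin{equation}\label{Q}
Q\lesssim F\cN+\mathcal I+\mathcal{II}_\eta+o(1)\cN^2 .
\end{equation}
For bounded $y$ we have $\varpi^{2\gamma}dx\,dt\sim e^{-2\gamma's}y^2dy\,ds$, where $2\gamma'=(4\gamma+11)/5$.

\smallskip\noindent\emph{Estimate for the term $\mathcal{III}_\eta$.}
With $V=r^{3/2}v$ we have $r^{5/2}D=(1-\frac52\vartheta V)\partial_\vartheta-\frac52V\partial_\sigma$. In the third region these coefficients are bounded in $C^1$ and the first is bounded below, by (iii) and \eqref{ball}. So trajectories reach $\vartheta=\theta$, where $\psi=0$, after a bounded change of $\sigma$ and with Jacobian $\sim1$. Integrating along them gives $\mathcal{III}_\eta\le C_\eta Q$.

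\smallskip\noindent\emph{Estimate for the term $\mathcal{II}_\eta$.}
Let $\tilde\psi=e^{-\gamma's}\psi$ and $\beta=\chi(2(y-1)/y_0)(y-1)^{1/2}/b$ for $y>1$. By (ii), $\beta$ and $\beta_s$ are bounded. The identity
\[
\iint_{y>1}\big(\beta_s+(\beta b)_y\big)\tilde\psi^2\,dy\,ds=-2\iint_{y>1}\beta\tilde\psi\,(\tilde\psi_s+b\tilde\psi_y)\,dy\,ds
\]
bounds $\iint_{1<y<1+y_0/2}(y-1)^{-1/2}\tilde\psi^2$ by $C\cN^2$. Hence $\mathcal{II}_\eta\lesssim\eta^{1/2}\cN^2$.

\smallskip\noindent\emph{Estimate for the term $\mathcal I$.}
For $y\le1$ we have $b^2+R_0\lesssim R$. Thus, with $B_1$ the unit ball of $\R^3$,
\begin{equation}\label{coreN}
\int e^{-2\gamma's}\int_{B_1}(\psi^2+\psi_s^2+R_0\psi_y^2)\,ds\lesssim\cN^2 .
\end{equation}
The operator $-\dv(R_0\nabla\,\cdot\,)$ is symmetric on $B_1$ and preserves the radial polynomials of each degree. So $L^2_{rad}(B_1)$ has an orthonormal basis of polynomial eigenfunctions $e_i$, with eigenvalues $\nu_i=\kappa i(2i+3)$, $i\ge0$. Let $c_i(s)=\int_{B_1}\psi e_i$. Bessel's inequality gives $\sum\nu_ic_i^2\le\int_{B_1}R_0\psi_y^2$. Hence all but finitely many modes contribute at most $\varepsilon\cN^2$ to $\mathcal I$ in total.

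Fix one of the remaining modes. Since $R_0$ vanishes linearly, a logarithmic cutoff gives a radial $\hat e\in C_c^\infty(B_1)$ with $\int_{B_1}|\hat e-e_i|^2+R_0|\nabla(\hat e-e_i)|^2\le\varepsilon'^2$. For $h\in C_c^\infty(\R)$ and $\varphi=e^{\delta s}h(s)\hat e(y)$,
\[
-\iint\varphi\,\cP\psi\,dx\,dt=\int e^{-\delta s}\int_{B_1}\big[(\psi_s+b\psi_y)(\varphi_s+b\varphi_y)+R\psi_y\varphi_y\big]\,ds .
\]
We first replace $(R,b)$ by $(R_0,0)$, using (i) on the support of $\hat e$. We then replace $\hat e$ by $e_i$, using \eqref{coreN}. This gives
\[
\Big|\int(c_i''-\delta c_i'-\nu_ic_i)h\,ds\Big|\lesssim\big(F+(\varepsilon'+o(1))\cN\big)\|e^{\gamma's}h\|_{H^1(\R)} .
\]
The roots of $x^2-\delta x-\nu_i$, $i\ge0$, are real and form a discrete set. If $\gamma'$ avoids it, the Fourier transform in $s$ yields $\|e^{-\gamma's}c_i\|\lesssim_iF+(\varepsilon'+o(1))\cN$. Therefore $\mathcal I\le2\varepsilon\cN^2+C_\varepsilon F^2$, once $\varepsilon'$ and then $\lambda$ are small.

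\smallskip
The first two estimates, for one fixed small $\eta$, give $\cN^2\lesssim Q+\mathcal I$. We insert \eqref{Q} with a smaller $\eta$, and take $\varepsilon$ and $\lambda$ small. This gives $\cN\lesssim F$.
\end{proof}

Let $\|f\|_{H^n_\gamma}=\sum_{i+|\alpha|\le n}\|\ell^{-\gamma+5i/2+|\alpha|}\partial_t^i\partial_x^\alpha f\|$.

\begin{prop}\label{prop:P}
Let $\gamma\in\R$, $\varepsilon>0$, $0<\theta\le1$, and let $\lambda$ be small. For every radial $f\in H^0_\gamma(\Omega(\theta,2\lambda))$ there is a radial solution to $\cP\psi=f$ such that, for all $n\ge0$,
\[
\|\psi\|_{H^{n+2}_{\gamma+5-\varepsilon}(\Omega(\theta/2,\lambda))}\le C_n\|f\|_{H^n_\gamma(\Omega(\theta,2\lambda))}.
\]
In particular, for radial $f\in\cS^\gamma$ there is a solution $\psi\in\cS^{\gamma+5-1/4}$.
\end{prop}

\begin{proof}
Choose $\gamma_1\in(\gamma-\varepsilon/2,\gamma)$ for which Lemma \ref{lem:P} holds. The Hahn-Banach theorem gives a solution with $\|\ell^{-\gamma_1-5}\psi\|\lesssim\|\ell^{-\gamma_1}f\|$. Now rescale a shell $\ell\sim2^{-i}$ to unit size. By Proposition \ref{prop:euler}, the inverse of the ellipticity constant and each $C^n$ norm of the coefficients are $O(2^{i\varepsilon'})$, for every $\varepsilon'>0$. The constants in the interior $H^{n+2}$ estimates depend polynomially on these quantities. Summing over the shells proves the bound. The last claim follows from the Sobolev embedding on each shell.
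\end{proof}

\subsection{The approximate solution}

\begin{prop}\label{prop:app}
There are radial functions $\tilde\rho,\tilde\phi$, defined for $t<0$ and $\ell$ small, with $\tilde\rho/\rho-1\in\cS^{3/4}$ and $\tilde\phi-\phi\in\cS^{1/4}$, which solve \eqref{Mad} up to errors in $\bigcap_\gamma\cS^\gamma$.
\end{prop}

\begin{proof}
Suppose that a pair with these two properties, defined on some $\Omega(\theta,\lambda)$, leaves errors $F\in\cS^{\gamma-11/2}$ and $G\in\cS^{\gamma-3}$ in \eqref{Mad}, with $\gamma\ge1$. The pair $(\rho,\phi)$ does so with $\gamma=1$. By Proposition \ref{prop:P}, solve $\cP\psi=-F-D^\dagger G$ with $\psi\in\cS^{\gamma-3/4}$. Add $\psi$ to the phase and $D\psi+G\in\cS^{\gamma-13/4}$ to the density.

This cancels the errors in the system linearized at $(\rho,\phi)$. Relative to the orders $-3$ and $-\frac12$ of $\rho$ and $\phi$, the correction has order $\gamma-\frac14\ge\frac34$. The remaining bilinear terms gain at least $\frac34$ more, and the change in $\Delta\sqrt\rho/\sqrt\rho$ gains $1$. So the new errors have $\gamma+\frac12$ in place of $\gamma$. We iterate, and sum the corrections on $\{t<0\}$ after multiplying them by $\chi(\ell/\lambda_i)$, with $\lambda_i\to0$ fast enough, as in Borel's lemma.
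\end{proof}

Fix a small $r_0\in(0,\frac14)$. For $-r_0^{5/2}<t<0$ put
\[
A=\chi(r/r_0)\sqrt{\tilde\rho},\qquad\Phi=\chi(r/2r_0)\tilde\phi,\qquad q=A^2-\Phi_t-\tfrac12|\nabla\Phi|^2,
\]
\[
\cD=\partial_t+\nabla\Phi\cdot\nabla+\tfrac12\Delta\Phi,\qquad H=-\tfrac12\Delta-q,\qquad Lz=i\cD z-Hz+2A^2\Re z .
\]
Then $u=e^{i\Phi}(A+z)$ solves \eqref{NLS} if and only if
\begin{equation}\label{eq:z}
Lz=-\mathcal E-2Az\Re z-A|z|^2-|z|^2z,\qquad\mathcal E=i\cD A-HA .
\end{equation}
By Proposition \ref{prop:app}, $\mathcal E\in\bigcap_\gamma\cS^\gamma$ and $q\in\cS^{-2}$. The functions $A,\Phi,q,\mathcal E$ are supported in $r<1$, and all their derivatives are bounded away from $(t,x)=0$. The operator $L$ is real-linear, and it is symmetric for $\langle z,z'\rangle=\Re\iint z\overline{z'}\,dx\,dt$.

\section{Virial estimate for the linearized NLS}\label{sec:4}

Fix an integer $k\ge2$. We choose the parameters in the order $N$, $r_1$, $h_0$, $r_2$, $T_0$, the first large and the others small. Constants denoted by $C$ depend only on $k$ and on the Euler flow. Constants denoted by $C'$, and implicit ones, may depend on everything except $r_2$, $T_0$ and the function being estimated.

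\subsection{Weights and commutators}
Take $r_1<r_0/2$ so small that Proposition \ref{prop:a} applies for $r\le2r_1$ and $0<\tau\le r_1^{5/2}$. By Proposition \ref{prop:app}, we may also assume that there
\begin{equation}\label{aA}
-a(A^2)_r\le\tfrac54A^2a_r,\qquad|a_t+\Phi_ra_r-a\Phi_{rr}|\le\frac CNAa_r .
\end{equation}
Define $W>0$ by $W^2=\chi(r/r_1)a_r+1-\chi(r/r_1)$, and from now on let $a=\int_0^rW^2dr'$. This leaves $a$ unchanged for $r\le r_1$. We have $W^{\pm1}\in\cS^{\pm N}$. For $r\ge2r_1$ we have $W=1$, and $a-r$ is a function of $t$ with bounded derivatives.

Let $\omega(x)\ge1$ be smooth and radial, equal to $1$ for $r\le1$ and to $r$ for $r\ge2$. Let $\mathfrak h>0$ be smooth, with $\mathfrak h(l)=l^8$ for $l\le\frac14$ and $\mathfrak h(l)=1$ for $l\ge\frac12$. We set
\[
h=h_0\mathfrak h(\ell/r_1),\qquad S=\omega^2-\dv(h^2\nabla),\qquad\|f\|_{n,w}=\sum_{|\alpha|\le n}\|w\omega^{n-|\alpha|}h^{|\alpha|}\partial^\alpha f\|_{L^2(\R^3)} .
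\]
For each $t<0$ the operator $S$ is positive and elliptic, and it is a harmonic oscillator for $r\ge2$. It is thus an automorphism of the Schwartz space, depending smoothly on $t$.

We say that $B=\sum_{|\alpha|\le2k}c_\alpha\partial^\alpha$ has \emph{size} $\beta(t,x)$ if $|\partial^{\alpha'}c_\alpha|\le\beta\,\omega^{2k-|\alpha|}h^{|\alpha|-|\alpha'|}$ for all $\alpha'\le\alpha$.

\begin{lemma}\label{lem:S}
Let $w>0$ be smooth, with $|\nabla w|\lesssim(\ell^{-1}+\ell^{-2})w$. If $h_0$ is small depending on $w$, then for Schwartz $f$ and for $B$ of size $\beta$,
\[
\|f\|_{2k,w}\le C\|wS^kf\|,\qquad\|wS^{-k}Bf\|\le C\|w\beta f\| .
\]
\end{lemma}

\begin{proof}
As $h_0\to0$, the quantities $h|\nabla\log w|$, $h/\ell$ and $h|\nabla\log\omega|$ tend to zero uniformly. Integration by parts then gives
\[
\|wSf\|^2=\|w\omega^2f\|^2+2\|w\omega h\nabla f\|^2+\|wh^2\nabla^2f\|^2+o(1)\|f\|_{2,w}^2 .
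\]
Apply this to $\partial^\alpha f$, $|\alpha|\le n$, with the weight $w\omega^{n-|\alpha|}h^{|\alpha|}$. The commutators contribute $o(1)\|f\|_{n+2,w}$, so $\|f\|_{n+2,w}\le C\|Sf\|_{n,w}$. Iterating proves the first bound. The second follows by duality from the first with weight $1/w$, because $|B^*\varphi|\le C\beta\sum_{|\alpha|\le2k}\omega^{2k-|\alpha|}h^{|\alpha|}|\partial^\alpha\varphi|$.
\end{proof}

By \eqref{prop-a}, we can choose a smooth function $\ell_1$ of $\ell$ such that $a\le CW^2\ell_1$ everywhere, with $\ell_1=\ell/N$ for $\ell\le r_1/2$ and $\ell_1$ a large multiple of $\ell$ for $\ell\ge r_1$. Let $E=S^{-k}[L,S^k]$.

\begin{lemma}\label{lem:E}
If $h_0$ is small, then $\|W\ell_1E\zeta\|\le\frac CN\|W\nabla\zeta\|+C'\|W\omega\zeta\|$ at each time.
\end{lemma}

\begin{proof}
For $r\le1$ we have
\begin{equation}\label{Sk}
S^k=1+\sum_{1\le|\alpha|\le2k}c_\alpha\partial^\alpha,\qquad|\partial_t^i\partial^{\alpha'}c_\alpha|\le C_{i,\alpha'}h^{|\alpha|}\ell^{-5i/2-|\alpha'|},
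\end{equation}
and the $c_\alpha$ are constant for $\ell\ge r_1/2$. Hence $[\Delta,S^k]=B_1\cdot\nabla+B_2$. Here $B_1$ has size $C\ell^{-1}\mathbf 1_{\{\ell\le r_1/2\}}$. The operator $B_2$, which comes from $\omega$, has size $C'\mathbf 1_{\{r\ge1\}}$.

The rest of $L$ consists of $i\partial_t$ and of terms of order at most one, with coefficients in $\cS^{-3}$ supported in $r<1$. By \eqref{Sk}, its commutator with $S^k$ has the form $B_3\cdot\nabla+B_4$, acting on real and imaginary parts. The sizes of $B_3$ and $B_4$ are $O(h\ell^{-5})\mathbf 1_{\{r\le1\}}$, uniformly in $h_0$. They tend to zero uniformly with $h_0$. We conclude by Lemma \ref{lem:S} with $w=W\ell_1$.
\end{proof}

\subsection{The a priori estimate}
Let $I=(-T_0,0)$. A \emph{test function} is a smooth, compactly supported map from $I$ to the radial Schwartz functions. From now on, unlabelled norms are taken over $I\times\R^3$.

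\begin{prop}\label{prop:main}
For every large $N$, one can choose $r_1$, $h_0$ and $T_0$ so that all test functions $\zeta$ satisfy
\[
\|W\nabla\zeta\|+\|W\omega\zeta\|\le C'\|W\omega S^{-k}LS^k\zeta\| .
\]
\end{prop}

\begin{proof}
Write $\zeta=\zeta_1+i\zeta_2$ and $F=S^{-k}LS^k\zeta$, so that $L\zeta=f:=F-E\zeta$. With $f_1=\Im f$ and $f_2=-\Re f$, this means
\begin{equation}\label{sys}
\cD\zeta_1-H\zeta_2=f_1,\qquad\cD\zeta_2+H\zeta_1-2A^2\zeta_1=f_2 .
\end{equation}
Let $\varepsilon_1=1/(4k)$ and
\[
\cZ=\|W(\ell^{-1-\varepsilon_1}+\omega)\zeta\|,\qquad\cX^2=\|W\nabla\zeta\|^2+\|WA\zeta_1\|^2+\cZ^2,\qquad\cF=\|W\omega F\| .
\]
We shall prove that $\cX\lesssim\cF$.

\smallskip\noindent\emph{The virial identity.}
Let $\mathbf a=ax/r$. The operator $\mathcal A=\mathbf a\cdot\nabla+\frac12\dv\mathbf a$ is skew-symmetric. Put $\cM=\mathcal A+\frac34W^2$. Integrating $\frac d{dt}\int\zeta_1\cM\zeta_2\,dx$ over $I$ and using \eqref{sys}, we get
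\begin{multline}\label{vir}
\langle H\zeta_2,\cM\zeta_2\rangle-\langle H\zeta_1,\cM^*\zeta_1\rangle+2\langle A^2\zeta_1,\cM^*\zeta_1\rangle\\
=-\langle\zeta_1,[\cD,\cM]\zeta_2\rangle-\langle f_1,\cM\zeta_2\rangle-\langle f_2,\cM^*\zeta_1\rangle .
\end{multline}
For real radial $\varphi$, since $a_r=W^2$,
\begin{align*}
\langle H\varphi,\mathcal A\varphi\rangle&=\iint\tfrac12W^2\varphi_r^2+\big(\tfrac12aq_r-\tfrac18\Delta\dv\mathbf a\big)\varphi^2,\\
\langle H\varphi,W^2\varphi\rangle&=\iint\tfrac12W^2\varphi_r^2-\big(qW^2+\tfrac14\Delta W^2\big)\varphi^2 .
\end{align*}
The coefficients of $\varphi^2$ are $O(W^2\ell^{-2-})$ near the origin and bounded elsewhere. So the left-hand side of \eqref{vir} equals
\[
\iint\tfrac78W^2|\nabla\zeta_2|^2+\tfrac18W^2|\nabla\zeta_1|^2+\big(a(A^2)_r+\tfrac32W^2A^2\big)\zeta_1^2+O(\cZ^2).
\]
By \eqref{aA}, this is at least $\frac18\cX^2-C'\cZ^2$.

Next, $[\cD,\cM]=(a_t+\Phi_ra_r-a\Phi_{rr})\partial_r+c$, for a function $c$. For $r\ge r_1$ both coefficients are bounded. For $r\le r_1$ we have \eqref{aA}, and $|c|\lesssim W^2\ell^{-5/2-}\lesssim W^2A\ell^{-1-\varepsilon_1}$. Hence the commutator term is at most $\frac CN\cX^2+C'\cX\cZ$.

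Finally, $|\cM\varphi|+|\cM^*\varphi|\le CW^2\ell_1|\nabla\varphi|+C'W^2|\varphi|$. By Lemma \ref{lem:E}, the last two terms in \eqref{vir} are at most $\frac CN\cX^2+C'\cX(\cZ+\cF)$. For $N$ large we obtain
\begin{equation}\label{step1}
\cX\le C'(\cZ+\cF).
\end{equation}

\smallskip\noindent\emph{Estimate for $\zeta_2$ near the singular point.}
We claim that, for some fixed small $\lambda<r_1/8$,
\begin{equation}\label{step2}
\mathcal Y:=\|W\ell^{-1-2\varepsilon_1}\zeta_2\mathbf 1_{\{\ell<\lambda/2\}}\|\le C'(\cX+\cF).
\end{equation}
Let $G=2AW^2\ell^{-2-4\varepsilon_1}\zeta_2\mathbf 1_{\{\ell<\lambda/2\}}$, extended by zero for $t\notin I$. Solve the equation with right-hand side $G$ by Proposition \ref{prop:P}, multiply the solution by $\chi(2\ell/\lambda)$, and call the result $\psi$. Then
\begin{equation}\label{Y}
\|\ell^{-N-5/2+3\varepsilon_1}Y\|\lesssim\mathcal Y,\qquad Y:=\sum_{i+|\alpha|\le2}\ell^{5i/2+|\alpha|}|\partial_t^i\partial^\alpha\psi| .
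\end{equation}
Moreover $\cP\psi-G$ is $O(Y)$, and it is supported where $\ell\ge\lambda/2$. Put $\eta_1=D\psi/(2A)$ and $\eta_2=A\psi$. By \eqref{sys},
\begin{equation}\label{pair}
\langle\zeta_2,\cD\eta_1-H\eta_2\rangle=\langle\zeta_1,\cD\eta_2-2A^2\eta_1\rangle+\langle H\zeta_1,\eta_1\rangle+\langle f_1,\eta_2\rangle-\langle f_2,\eta_1\rangle .
\end{equation}
Up to terms containing the factor $\cD A$ or $HA$, which vanish to infinite order,
\[
2A(\cD\eta_1-H\eta_2)=\partial_tD\psi+\dv(D\psi\,\nabla\Phi+A^2\nabla\psi),\qquad\cD\eta_2-2A^2\eta_1=A\nabla(\Phi-\phi)\cdot\nabla\psi .
\]
Proposition \ref{prop:app} thus gives
\[
\cD\eta_1-H\eta_2=\frac G{2A}+O(\ell^{-11/4-}Y),\qquad\cD\eta_2-2A^2\eta_1=O(\ell^{-13/4-}Y).
\]
We also have $|\eta_1|+\ell|\nabla\eta_1|\lesssim\ell^{-1-}Y$ and $|\eta_2|+\ell|\nabla\eta_2|\lesssim\ell^{-3/2-}Y$. On $\{\ell<2\lambda\}$, the functions
\[
\ell^{N-3/2+}\zeta_1,\qquad\ell^{N-1+}\zeta,\qquad\ell^{N+}\nabla\zeta,\qquad\ell^{N+}F,\qquad\ell^{N+1+}E\zeta
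\]
have $L^2$ norm $O(\cX+\cF)$.

Now $\langle\zeta_2,G/2A\rangle=\mathcal Y^2$. Every other term in \eqref{pair} is bounded by
\[
C'(\cX+\cF)\|\ell^{-N-5/2+\gamma-}Y\|
\]
for some gain $\gamma$. The two $O$-terms have $\gamma=\frac34$, and the terms containing $F$ have $\gamma\ge1$. The term $\langle H\zeta_1,\eta_1\rangle$, after one integration by parts, has $\gamma=\frac12$. So does the pairing of $E\zeta$ with $\eta_1$.

For the pairing of $E\zeta$ with $\eta_2$, this count only gives $\gamma=0$. To improve it we use the identity
\[
E\zeta=[L,S^k]\zeta-(S^k-1)E\zeta .
\]
Take a smooth dyadic partition $\sum_l\theta(\ell/l)^2=1$. At a fixed time, work in the variable $x/l$ on the support of $\theta(\ell/l)$. Since $h/\ell\lesssim l^7$, \eqref{Sk} shows that all coefficients of $S^k-1$ and of $l^2[L,S^k]$ are $O(l^5)$, together with their derivatives. Let $\mathcal Q_l$ be the $L^2$ norm of $|E\zeta|+l^{-2}|\zeta|$ on this support. Then $\theta(\ell/l)E\zeta$ is $O(\mathcal Q_l)$ in $L^2$ and $O(l^5\mathcal Q_l)$ in $H^{-2k-1}$. By interpolation, it is $O(l^{5/(2k+1)}\mathcal Q_l)$ in $H^{-1}$. We pair it with $\theta(\ell/l)\eta_2\in H^1$, sum in $l$ and integrate in time. This gives $\gamma=5/(2k+1)$.

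All the gains are at least $1/k=4\varepsilon_1$. By \eqref{Y} we get $\mathcal Y^2\lesssim(\cX+\cF)\mathcal Y$, which is \eqref{step2}.

\smallskip\noindent\emph{Estimate for the term $\cZ$.}
Let $r_2$ be small and $T_0\le r_2^{5/2}$. Where $r\le2r_2$ we have $\ell\lesssim r_2$ and $\ell^{-1-\varepsilon_1}\lesssim\ell^{\varepsilon_1}A$. By \eqref{step2}, this region contributes at most $C'r_2^{\varepsilon_1}(\cX+\cF)$ to $\cZ$.

For the remaining region, let $\tilde\omega=(1-\chi(r/r_2))\omega$. The equation $L\zeta=f$ gives
\[
\Big|\frac d{dt}\int\tilde\omega^2|\zeta|^2dx\Big|\le C_{r_2}\int_{r\ge r_2}\big(\omega|\zeta||\nabla\zeta|+\omega^2|\zeta|^2+\omega^2|\zeta||f|\big)\,dx .
\]
By Lemma \ref{lem:E}, the right-hand side has time integral at most $C_{r_2}(\cX+\cF)^2$. Since $\zeta$ vanishes near $t=0$, we get $\|W\tilde\omega(1+\ell^{-1-\varepsilon_1})\zeta\|\le C_{r_2}T_0^{1/2}(\cX+\cF)$. Here $C_{r_2}$ does not depend on $T_0$. Altogether,
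\[
\cZ\le\big(C'r_2^{\varepsilon_1}+C_{r_2}T_0^{1/2}\big)(\cX+\cF).
\]
We choose $r_2$ and then $T_0$ small. Then \eqref{step1} yields $\cX\lesssim\cF$.
\end{proof}

\section{Strong collapse for the focusing cubic NLS}\label{sec:5}

It suffices to prove the theorem for $n=2k-1$, $k\ge2$. The space $\Sigma^n$, with norm $\sum_{|\alpha|\le n}\|\omega^{n-|\alpha|}\partial^\alpha f\|_{L^2(\R^3)}$, is an algebra on which $e^{it\Delta/2}$ acts as a strongly continuous group. Let $\fd>0$ be a smooth function of $\ell$, equal to $\ell$ for $\ell\le\frac12$ and to $1$ for $\ell\ge1$.

\subsection{A right inverse for $L$}

\begin{prop}\label{prop:inv}
For every large $N$ there are $T_0>0$ and a bounded real-linear operator
\[
\mathcal R:\ \fd^{N+25k}L^2(I;\Sigma^n_{rad})\to\fd^{N-25k}\mathcal C(\bar I;\Sigma^n_{rad})
\]
such that $L\mathcal Rf=f$ on $I\times\R^3$.
\end{prop}

\begin{proof}
Let $f$ have norm one in the first space. Then $\int_I\|f\|^2_{n,1/W}\,dt\lesssim1$. For a test function $\zeta$, integration by parts and Proposition \ref{prop:main} give
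\[
|\langle S^k\zeta,f\rangle|\lesssim\int_I\|\zeta\|_{1,W}\|f\|_{n,1/W}\,dt\lesssim\|W\omega S^{-k}LS^k\zeta\| .
\]
By the Riesz theorem there is a radial $G$, linear in $f$, with $\|G\|\lesssim1$ and $\langle S^k\zeta,f\rangle=\langle W\omega S^{-k}LS^k\zeta,G\rangle$. Set $z=\mathcal Rf=S^{-k}(W\omega G)$. Since $S^k\zeta$ ranges over all test functions and $L$ is symmetric, $Lz=f$. We may assume that $h_0$ is small enough for Lemma \ref{lem:S} to hold with $w=(W\omega)^{-1}$. Since $W^{-1}h^{|\alpha|}\gtrsim\fd^{-N+16k+1}$ for $|\alpha|\le2k$, we obtain
\begin{equation}\label{zreg}
\sum_{|\alpha|\le n+1}\big\|\fd^{-N+16k+1}\omega^{n-|\alpha|}\partial^\alpha z\big\|\lesssim1 .
\end{equation}
Let $\tilde z=\fd^{-N+25k}z$. Then $(i\partial_t+\frac12\Delta)\tilde z-\fd^{-N+25k}f$ is a combination of $z$, $\bar z$ and $\nabla z$, with coefficients in $\cS^{-N+25k-3}$ supported in $r\le1$. By \eqref{zreg}, both $\tilde z$ and $(i\partial_t+\frac12\Delta)\tilde z$ are bounded in $L^2(I;\Sigma^n)$. Duhamel's formula, averaged over the initial time, bounds $\tilde z$ in $\mathcal C(\bar I;\Sigma^n)$.
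\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Take $N\ge80k$ large. Let $\mathcal B_0$ and $\mathcal B_1$ be the domain and the target of $\mathcal R$. The functions $\fd^{N-75k}A$ and $\fd^{2N-100k}$ have bounded spatial derivatives up to order $n$. So the nonlinear terms in \eqref{eq:z} are bounded quadratic and cubic maps from $\mathcal B_1$ to $\mathcal B_0$. Since $\mathcal E$ vanishes to infinite order, $\|\mathbf 1_{\{t>-T\}}\mathcal E\|_{\mathcal B_0}\lesssim T^{1/2}$.

We keep $T_0$ fixed and take $T<T_0$ small. The contraction principle gives a solution to
\[
z=-\mathcal R\big(\mathbf 1_{\{t>-T\}}\mathcal E+2Az\Re z+A|z|^2+|z|^2z\big),\qquad\|z\|_{\mathcal B_1}\lesssim T^{1/2}.
\]
Then $u=e^{i\Phi}(A+z)\in\mathcal C([-T,0);\Sigma^n)$ solves \eqref{NLS}. The function $z$ is bounded, and it converges in $L^2$ as $t\uparrow0$. Hence $u(t)$ converges in $L^2(|x|>r)$, for every $r>0$, to $u^*=e^{i\Phi(0)}(A(0)+z(0))$.

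Recall that $A^2=\chi(r/r_0)^2\rho\,(1+O(\ell^{1/2}))$. In the exterior, (iii) gives $\tau^{6/5}\rho\lesssim y^{-3}j(\sigma)$. This tends to zero uniformly as $t\uparrow0$, because $s=\sigma+\frac52\log y\to\infty$. Together with (i), this proves \eqref{m1}.

By (i), the mass of $A$ in $\{y\le1+y_0\}$ tends to $M_0$. By (iii), its mass in the part of the exterior where $|x|\le r$ is at most
\[
C\int_{\sigma(r)}^\infty j(\sigma')\,d\sigma'=C\mu(\sigma(r)),
\]
which tends to zero with $r$, uniformly in $t$. This proves \eqref{m2}. It also gives
\[
\|u^*\|_{L^2}\le C\mu(\sigma(2r_0))^{1/2}+C'T^{1/2}\le\epsilon,
\]
if first $r_0$ and then $T$ are small.

Finally, \eqref{m1} and the conservation of mass imply $\tau^{6/5}\|u(t)\|_{L^4}^4\to\int R_0^2\,dy=\frac{12}{175}M_0$. The conservation of energy then gives \eqref{m3}. \qed

\appendix
\section{A Cauchy-Kovalevskaya lemma}\label{app}

The following variant of the theorem in \cite{Ni} allows a coefficient which is only integrable.

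\begin{lemma}\label{lem:CK}
Given $K_0,\Lambda_0>0$, there are $\Lambda,\varepsilon_0,C>0$ with the following property. Let $F_0(y,s,\xi)$, $F_1(y,s,\xi)$ and $g(y,s)$ be continuous, with values in $\mathbb C^2$, for $0\le y\le Y$. Let them be holomorphic for $|s|<\Lambda$ and $\xi\in\mathbb C^2$, $|\xi|<1$. Assume that
\[
F_i(y,s,0)=0,\qquad|\partial_\xi F_i|\le k(y),\qquad\int_0^Yk\le K_0,\qquad|g|\le\varepsilon\le\varepsilon_0 .
\]
Let $B(y,y')$ be a matrix of norm at most one, continuous for $0<y'\le y$. Then the Picard iterates for
\[
\xi(y,s)=g(y,s)+\int_0^yB(y,y')\big\{F_0(y',s,\xi(y',s))+\partial_s[F_1(y',s,\xi(y',s))]\big\}\,dy'
\]
converge uniformly on $[0,Y]\times\{|s|<\Lambda_0\}$ to a solution with $|\xi|\le C\varepsilon$. Continuous solutions which are holomorphic in $s$ are unique.
\end{lemma}

\begin{proof}
Let $\theta(y)=144\int_0^yk$ and $\Lambda=\Lambda_0+144K_0+1$. Put $d_n=\min\{1,\Lambda-1+2^{-n}-|s|-\theta(y)\}$. Starting from $\xi^0=0$, define
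\[
e_n=\sup_{d_n>0}d_n^2e^{-\theta}|\xi^{n+1}-\xi^n| .
\]
Then $e_0\le\varepsilon$. Suppose that $e_i\le8^{-i}\varepsilon$ for $i\le n$. On $\{d_{n+1}>0\}$ we have $d_i\ge2^{-i-1}$ for $i\le n$. So $|\xi^n|,|\xi^{n+1}|\le8e^{144K_0}\varepsilon<1$ there.

On this set, the differences $F_i(\xi^{n+1})-F_i(\xi^n)$ are therefore bounded by $ke^\theta d_{n+1}^{-2}e_n$. By Cauchy's inequality on discs of radius $d_{n+1}/2$, their $s$-derivatives are bounded by $8ke^\theta d_{n+1}^{-3}e_n$. Since
\[
\int_0^yke^\theta d_{n+1}^{-3}\,dy'\le\frac2{144}\,e^{\theta(y)}d_{n+1}(y,s)^{-2},
\]
we get $e_{n+1}\le e_n/8$. This proves the convergence and the bound.

Suppose that two solutions agree for $y\le y_*$. The same estimate, started at $y_*$ on a small disc, shows that they agree in a small cone beyond $y_*$. By analytic continuation in $s$, they agree for all $y$ slightly larger than $y_*$. This local argument proves uniqueness.
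\end{proof}

\end{document}
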